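# The extinction time of subcritical attractive growth models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the survival probability of every subcritical attractive growth model on $\mathbb Z^d$, in discrete time, decays at least polynomially. For $d\ge3$ we find an open set of such models whose decay is only polynomial. Unlike the contact process, these models have no quasi-stationary distribution modulo translations, and their survival transition is not sharp.

## 1. Introduction

An attractive growth model describes a population in which neighbors can only help. Its state at time $t=0,1,2,\dots$ is the set $\eta_t\subseteq\mathbb Z^d$ of occupied sites. Given $\eta_t$, each site $x$ is independently occupied at time $t+1$ with probability $p(\eta_t-x)<1$, where $p$ is increasing, has finite range and vanishes on the empty set. We assume that a lone particle can persist and give birth at adjacent sites. The family $p_\lambda=1-(1-p)^\lambda$ has a critical value $0<\lambda_c<\infty$: finite populations can survive if $\lambda>\lambda_c$, and die out if $\lambda<\lambda_c$. The basic example is oriented percolation, the discrete-time contact process.

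We study the extinction time $\tau$ in the *subcritical* phase $\lambda<\lambda_c$. Let $\zeta_t$ be the class of $\eta_t$ modulo translations. A law $\nu$ on classes of finite non-empty sets is a *quasi-stationary distribution* (QSD) if $\mathbb P^\nu(\zeta_t\in\cdot\mid\tau>t)=\nu$ for all $t$. Under a QSD the time $\tau$ is geometric, so quasi-stationarity requires exponential tails.

For the contact process the picture is complete. The tail of $\tau$ is exponential for every $\lambda<\lambda_c$ [Men86, AB87, BG91], a property called *sharpness*. A QSD exists [FKM96, SS14, AEGR15], and Arrejoría, Groisman and Rolla proved that it is unique [AGR19]. They attribute uniqueness to spatial constraints, and [GRT25] obtains it for other spatial populations. All these processes are *additive*: the descendants of a set are the union of the descendants of its points. See [CS26] for sharpness in a general additive setting.

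Two general theorems hold without additivity. Bezuidenhout and Gray proved that survival from finite sets is an open condition [BG94]. Hartarsky proved exponential decay in the interior of the region where the empty state is the only equilibrium [Har22]. As he points out, these theorems leave a gap, the *cooperative survival* phase, where finite populations die and infinite ones persist. Toom's models lie there [Too80]. We know of no general bound on the tail of $\tau$ in this phase.

This paper determines what is left of sharpness without additivity. For every model and every $\lambda<\lambda_c$, the tail of $\tau$ decays at least polynomially (Theorem 3.1). No faster decay holds in general: for $d\ge3$, an open set of subcritical models has tails lying between two powers of $t$ (Theorem 4.2). These models have an intermediate phase with extinction and no QSD (Theorem 4.1).

Power laws away from criticality are familiar from the Griffiths phases of disordered systems [Noe88]. Our examples are translation invariant, and the power law withstands all small changes of the rule. They are built on an automaton that erases finite sets very slowly. Such an automaton was first given in [MT06], but that one is unstable under noise. We do not treat continuous time. We also leave open whether sharpness holds for $d\le2$, and whether $\mathbb E\tau<\infty$ for all $\lambda<\lambda_c$.

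Section 2 contains the construction of the processes and the tools. Section 3 proves polynomial decay, and Section 4 constructs the models without a QSD.

## 2. Preliminaries and main tools

### 2.1. Graphical representation

Fix a finite $\mathcal N\subseteq\mathbb Z^d$ containing the origin and its neighbors. A *rule* is an increasing function $p$ from subsets of $\mathcal N$ to $[0,1)$, with $p(\emptyset)=0$ and $p(\{x\})>0$ for $\|x\|_1\le1$. Write $p(\eta)=p(\eta\cap\mathcal N)$. Given independent uniform variables $U_{x,t}$ on $[0,1]$, let

$$\eta_t=\{x: U_{x,t}<p(\eta_{t-1}-x)\},\qquad \tau=\inf\{t:\eta_t=\emptyset\}.\tag{2.1}$$

By default $\eta_0=\{0\}$. The rule *dies out* if $\tau<\infty$ a.s. It then dies out from every finite set, since any finite set is covered with positive probability. The rule is *subcritical* if $p_\lambda$ dies out for some $\lambda>1$.

The process *restricted* to a space-time region is obtained by keeping all other points empty. Decreasing the initial set or the region decreases the process. A function or event is *monotone* if it does not decrease when the $U_{x,t}$ are lowered.

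The *$r$-sprinkling* $V^r$ is obtained from $U$ by setting each variable to $0$ with probability $r$, using independent *sprinkling bits*. It drives the rule $(r+(1-r)p)\mathbf 1_{p>0}$. If $p$ is subcritical, this rule dies out for small $r$.

### 2.2. Three inequalities

Here and in Section 3 we round each $U_{x,t}$ down to a value of $p$. This does not affect (2.1). The variables become *letters* from a finite alphabet, each of positive probability. Fix $\varepsilon\in(0,\frac14)$. Constants may depend on $p$ and $\varepsilon$.

The next lemma contains forms of hypercontractivity [AG76] and reverse hypercontractivity [MOS13].

**Lemma 2.2.** *There is $\alpha\in(0,1)$ such that, for every event $A$ depending on finitely many letters:*

*(a) $\mathbb E[\mathbb P(V^r\in A\mid U)^2]\le\mathbb P(V^r\in A)^{1+\alpha}$ for all $r\in[\varepsilon,2\varepsilon]$;*

*(b) if $A$ is monotone, then $\mathbb E\log\mathbb P(V^\varepsilon\in A\mid U)\ge\varepsilon^{-1}\log\mathbb P(U\in A)$.*

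*Proof.* Let $Kf(U)=\mathbb E[f(V^r)\mid U]$. For one letter, $Kf=(1-r)f+rf(0)$.

For (a) it suffices to find $s\in(1,2)$ with $\|Kf(U)\|_2\le\|f(V^r)\|_s$ for all $f\ge0$. This tensorizes by Minkowski's inequality, so consider one letter and normalize $\mathbb Ef(V^r)=1$. Strict convexity and compactness give $\operatorname{Var}Kf\le(1-2c)\operatorname{Var}f$, with $c>0$ uniform in $r$. As $f\to1$ we have $\|f\|_s^2=1+(s-1+o(1))\operatorname{Var}f$, uniformly in $r$ and $s\in[1,2]$. So the inequality holds in a fixed neighborhood of $f=1$ for $s\ge2-c$. On the compact complement it is strict at $s=2$, and hence holds for $s$ near $2$.

For (b) take $r=\varepsilon$. We show that $\mathbb E\log Kf\ge\log\|f(U)\|_\varepsilon$ for monotone $f>0$, and then let $f\downarrow\mathbf 1_A$. For one letter normalize $f(0)=\max f=1$. For $y\in(0,1]$,
$$\log(\varepsilon+(1-\varepsilon)y)\ge(y^\varepsilon-1)/\varepsilon .$$
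Indeed, the two sides agree at $1$, and the left side has the smaller derivative because $\varepsilon+(1-\varepsilon)y\ge y^{1-\varepsilon}$. Take expectations and use $x-1\ge\log x$. For two groups of letters, the reverse Minkowski inequality gives the induction step:
$$\mathbb E_2\mathbb E_1\log K_1K_2f\ge\mathbb E_2\log\|K_2f\|_{\varepsilon,1}\ge\mathbb E_2\log K_2\|f\|_{\varepsilon,1}\ge\log\|f\|_\varepsilon.\qquad\square$$

Talagrand's inequality [Tal94, Theorem 1.5] states that a function $G$ of independent Bernoulli($r$) bits, $r\in[\varepsilon,2\varepsilon]$, satisfies
$$\operatorname{Var}G\le C\sum_i\frac{\|\Delta_iG\|_2^2}{\log(e\|\Delta_iG\|_2/\|\Delta_iG\|_1)},$$
where $\Delta_iG$ is $G$ minus its average over bit $i$. Suppose that $G$ is increasing with values in $[0,1]$. Its *influence* $b_i$ is its mean increment when bit $i$ goes from $0$ to $1$. We have $\|\Delta_iG\|_2^2\le\|\Delta_iG\|_1\le b_i$, and $y^2/\log(ey/x)$ increases in $y\ge x$. So the $i$-th term is at most $2b_i/\log(1/b_i)$, and Russo's formula gives

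$$\operatorname{Var}G\le\frac{C}{\log(1/\max_ib_i)}\,\frac{d}{dr}\mathbb EG.\tag{2.3}$$

### 2.3. Islands of bad points

This subsection is used only in Section 4. Let $D=d+1$ and use the sup norm on $\mathbb Z^D$. Consider a random set $E\subseteq\mathbb Z^D$ such that

$$\mathbb P(F\subseteq E)\le\delta^{|F|}\quad\text{for all finite }F.\tag{2.4}$$

Let $\gamma=\frac32$ and, for $k\ge0$,
$$L_k=L^{\gamma^k},\qquad\rho_k=L_k^{5/4},\qquad w_k=\lceil\gamma^k\rceil,\qquad m_k=\lfloor\log_{200}(\rho_k/L_k)\rfloor.$$
Here $L$ is an absolute constant, large enough for the comparisons of scales below. In particular $m_k\ge3000\gamma^k$.

Set $E_0=E$. A point $z\in E_k$ is *$k$-isolated* if no $z'\in E_k$ has $L_k<|z-z'|\le L_{k+1}/4$. The $k$-isolated points split into *$k$-islands* of diameter at most $L_k$, at mutual distances greater than $L_{k+1}/4$. To obtain $E_{k+1}$ from $E_k$, delete the first $w_k$ points of each $k$-island in lexicographic order, or all of them if there are fewer.

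This modifies the decomposition of Gács [Gác86], in which whole islands are deleted. The partial deletion resembles the recursion of [DR14], and the counting below follows the multiscale entropy idea of [FS82].

**Lemma 2.5.** *If $\delta$ is small enough, then $\mathbb P(z\in E_n)\le\delta^{\gamma^n/14}$ for all $z$ and $n$.*

*Proof.* Suppose that $z\in E_n$. We construct sets $P_k\subseteq W_k\subseteq E_k$, where $P_k$ is a maximal subset of $W_k$ with mutual distances greater than $L_k$. Start with $P_n=W_n=\{z\}$. To obtain $W_k$ from $W_{k+1}$, do the following for each $u\in P_{k+1}$.

- If $u$ is not $k$-isolated, add a point $u'\in E_k$ with $L_k<|u-u'|\le L_{k+1}/4$.
- If $u$ is $k$-isolated, add the points deleted from its island. There are $w_k$ of them, because $u$ was not deleted.

Let $i_k$ count the $u$ of the second kind. The points $u$ and $u'$ have mutual distances greater than $L_k$, and we extend them to $P_k$. Then $|P_k|\ge2|P_{k+1}|-i_k$. The deleted points are all distinct, so $\sum_k\gamma^ki_k\le|W_0|$. Therefore $H=\sum_{k\le n}\gamma^k|P_k|$ satisfies $H\le|P_0|+\frac34H+\frac34|W_0|$, and
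$$\gamma^n\le H\le7|W_0|.$$

Each $P_k$ lies within distance $L_{k+1}$ of $P_{k+1}$, and $W_0$ lies within distance $L$ of $P_0$. By (2.4), it is enough to show that $\sum\delta^{H/14}\le1$, the sum being over all sequences $(P_n,\dots,P_0,W_0)$ with these two properties and $P_n=\{z\}$.

Put $b=2^{(3L)^D}$ and $x_k=\delta^{\gamma^k/14}$. Given $P_0$, there are at most $b^{|P_0|}$ choices of $W_0$. For small $\delta$, uniformly in $k$,
$$\sum_{P_k}(bx_k)^{|P_k|}\le\exp\big(bx_k(3L_{k+1})^D|P_{k+1}|\big)\le b^{|P_{k+1}|}.$$
Summing successively over $P_0,\dots,P_{n-1}$ leaves $bx_n\le1$. $\square$

The *center* of a $k$-island is its first point. Its *window*, of *level* $k$, is the ball of radius $\rho_k$ around the center. Windows of level $k$ are at least $L_{k+1}/8$ apart. A *path* is a sequence in $\mathbb Z^D$ whose steps have length at most $12$ and lower the last coordinate, time, by one.

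Suppose that a path starts outside the ball of radius $\rho_k$ around a point $c$, and comes within distance $L_k$ of $c$. Let $r=200^iL_k$ with $0\le i<m_k$. Consider the piece that ends when the path first comes within distance $r$ of $c$, and begins at the last earlier point at distance at least $100r$. We call these $m_k$ pieces the *crossings* of the ball. They lie inside the ball and are more than $L_k$ apart in time.

**Lemma 2.6.** *(a) In a path of $m\ge L_k$ steps, at most $m/100$ steps start in windows of level below $k$.*

*(b) Let $\ell$ be linear with $|\ell(z)|\le3|z|$. A crossing as above cannot increase $|\ell(\cdot-c)|$ by one at every step that starts outside the windows of level below $k$.*

*Proof.* For $j<k$, the path meets at most $1+96m/L_{j+1}\le97m/L_{j+1}$ windows of level $j$, and spends at most $3\rho_j$ steps in each. Since $291\sum_jL_j^{-1/4}\le1/100$, part (a) follows.

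A crossing has $m>8r$ steps, each changing $\ell$ by at most $36$. If (b) failed, the final value of $|\ell(\cdot-c)|$ would be at least $0.99m-0.36m>3r$. But the crossing ends within distance $r$ of $c$. $\square$

## 3. Polynomial decay of the survival probability

**Theorem 3.1.** *For every $d\ge1$ and every subcritical rule there is $a>0$ such that $\mathbb P(\tau>t)\le t^{-a}$ for all large $t$.*

A population that lives for time $T$ makes $T$ attempts to found another one. If each attempt succeeds with probability $T^{-a}$, one expects survival. The difficulty is that the attempts are correlated with each other and with their parent. The first lemma shows that sprinkling removes this obstruction. Talagrand's inequality is used with sprinkling in a related way in [DKT19].

**Lemma 3.2.** *For every $\delta>0$ there is $a_0>0$ such that the following holds for all large $T$, uniformly in $A$ and $X$. Let $A$ be a monotone event depending on finitely many letters at positive times, with $\mathbb P(U\in A)\ge T^{-a_0}$. Let $X_1,\dots,X_T$ be random sites, with $X_t$ independent of the letters of $U$ after time $t$, and let the sprinkling bits be independent of $(U,X)$. If $A_t$ is the translate of $A$ by $(X_t,t)$, then*
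$$\mathbb P\big(V^{2\varepsilon}\in A_1\cup\dots\cup A_T\big)\ge1-\delta.$$

The second lemma provides an event that spreads the population in space.

**Lemma 3.3.** *There are $c>0$ and an integer $N\ge2$ such that, for every large $T$, one can find $v\in\mathbb R$ and $W\ge1$ with the following property. Write $y=x_1-vt$. Let $A$ be the event that the process restricted to $\{|y|\le4W\}$ has a particle with $|y-jW|\le W$, for each $j=-3,\dots,3$ and each time in $[(N-1)T,(N+1)T]$. Then*
$$\mathbb P(A)\ge\big(c\,\mathbb P(\tau>T)/\log T\big)^{14(N+1)}.$$

*Proof of Theorem 3.1.* Choose $\varepsilon$ so that the $4\varepsilon$-sprinkled rule dies out. Let $\delta$ be a small absolute constant and $a=a_0/(15(N+1))$. Suppose that $\mathbb P(\tau>T)>T^{-a}$ for some large $T$. Then the event $A$ of Lemma 3.3 satisfies the hypothesis of Lemma 3.2. We reach a contradiction by comparison with oriented percolation, in the spirit of [BG94].

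Let $V_0,V_1,\dots$ be $2\varepsilon$-sprinklings of the same $U$, with independent bits. For $n\ge0$ and $i+n$ even, let
$$B_{i,n}=\{(x,t):|y-iW|\le2W,\ nNT<t\le nNT+T\}.$$
In each box we choose one point at each of its $T$ times, and declare some of these points *real*. For $n=0$ the points are deterministic, and they are real when $i=0$.

A real point of $B_{i,n}$ launches a process from a single particle. This process is driven by $V_n$, restricted to values of $y$ within $4W$ of its initial value, and run for time $(N+1)T$. At each time of $B_{i,n+1}$, we choose the lexicographically first particle in that box among the processes launched from $B_{i\pm1,n}$, and declare it real. If there is none, we choose a deterministic point, which is not real.

Call $(i,n)$ *open* if $V_n$ belongs to the translate of $A$ by one of the chosen points of $B_{i,n}$. If $(i,n)$ is open and all its points are real, then the definition of $A$ shows that all chosen points of $B_{i\pm1,n+1}$ are real.

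Condition on all variables up to time $nNT$. By Lemma 3.2, each $(i,n)$ is closed with probability at most $\delta$. Its state depends only on the variables with $|y-iW|\le7W$ and time at most $(n+2)NT$. Sites whose values of $i$ differ by at least $15$ are thus conditionally independent. Given any $m$ sites, keep the largest class of $(i\bmod15,\ n\bmod2)$ and condition successively on $n$. This shows that all $m$ sites are closed with probability at most $\delta^{m/30}$. For small $\delta$, the contour argument [Dur84, §10] gives an infinite open oriented path from $(0,0)$ with positive probability.

At each time at most two of the fields $V_n$ are in use. All the launched processes are therefore dominated by one $4\varepsilon$-sprinkled process, to which $T$ particles are added at times $1,\dots,T$. This process survives with positive probability and is finite at time $T$. That contradicts the choice of $\varepsilon$. $\square$

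It remains to prove the two lemmas.

*Proof of Lemma 3.2.* Write $z_t=(X_t,t)$, and let $\mathbb P'$ denote conditional probability given $(U,X)$. A point is *pivotal* for an event if changing its letter can change the outcome.

We first show that no point is likely to be pivotal for many of the $A_t$. For $r\in[\varepsilon,2\varepsilon]$, let $I_z(r)$ be the probability that $z$ is pivotal for $A$ in $V^r$, and let $I=\sum_zI_z$. If $z$ is pivotal and $U_z$ is the largest letter, then the sprinkling bit at $z$ decides $A$. Hence $\frac d{dr}\mathbb P(V^r\in A)\ge cI(r)$, and $\int_\varepsilon^{2\varepsilon}I\,dr\le C$.

Let $J=\{z:I_z>T^{-1/2}\}$, so that $|J|\le T^{1/2}I$, and let
$$Q_t=\max_{z\notin J}\mathbb P'(z+z_t\text{ is pivotal for }A_t\text{ in }V^r).$$
The letters after time $t$, seen from $z_t$, have their original law. Lemma 2.2(a) gives
$$\mathbb EQ_t^2\le\sum_{z\notin J}I_z^{1+\alpha}\le T^{-\alpha/2}I.$$
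The points $z_t$ are distinct, so for every $z$,
$$\frac1T\sum_t\mathbb P'(z\text{ is pivotal for }A_t\text{ in }V^r)\le Q(r):=\frac1T\Big(|J|+\sum_tQ_t\Big).\tag{3.4}$$
The preceding bounds give $\mathbb E\int_\varepsilon^{2\varepsilon}Q\,dr\le CT^{-\alpha/4}$. Thus, with probability $1-o(1)$, the set $\mathcal R=\{r\in[\varepsilon,2\varepsilon]:Q(r)\le T^{-\alpha/8}\}$ has length at least $\varepsilon/2$.

Now select each $t\le T$ independently with probability $h$. Let $\Phi(r,h)$ be the $\mathbb P'$-probability that $V^r\in A_t$ for some selected $t$. Let $G$ be the same probability given the sprinkling bits as well. By (3.4), the influences of $G$ are at most $hTQ(r)$. We follow the curve
$$h(r)=T^{-1+\alpha(r-\varepsilon)/(16\varepsilon)},\qquad\varphi(r)=\Phi(r,h(r)).$$
For $r\in\mathcal R$ the influences are at most $T^{-\alpha/16}$. Split the variance by conditioning on the sprinkling bits. Applying (2.3) to $G$, and the Efron–Stein inequality to the selection, we get
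$$\varphi(1-\varphi)\le\frac C{\log T}\,\partial_rΦ+h\,\partial_h\Phi\le\frac{C'}{\log T}\,\varphi'\qquad(r\in\mathcal R).$$
The function $\varphi$ is non-decreasing. So if $\mathcal R$ has length at least $\varepsilon/2$, the ratio $\varphi/(1-\varphi)$ grows by a factor of at least $T^{2c_1}$ between $\varepsilon$ and $2\varepsilon$. Here $c_1>0$ does not depend on $a_0$.

Finally we bound $\varphi(\varepsilon)$. Let $g_t=\mathbb P'(V^\varepsilon\in A_t)$. Considering selections of exactly one time,
$$\varphi(\varepsilon)\ge\frac1{eT}\sum_tg_t\ge\frac1e\exp\Big(\frac1T\sum_t\log g_t\Big).$$
By Lemma 2.2(b), $\mathbb E[-\log g_t]\le(a_0/\varepsilon)\log T$. Markov's inequality gives $\varphi(\varepsilon)\ge T^{-c_1}/e$ with probability at least $1-a_0/(\varepsilon c_1)$. On both good events, $1-\varphi(2\varepsilon)\le eT^{-c_1}$. Taking $a_0=\delta\varepsilon c_1/2$ finishes the proof. $\square$

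*Proof of Lemma 3.3.* Let $R$ be the range of the rule and $\theta=\mathbb P(\tau>T)$. Define
$$f(w)=\max_{u\in\mathbb R}\mathbb P\big(\tau>T,\text{ and }|x_1-ut|\le w\text{ for all }t\le T,\ x\in\eta_t\big).$$
Then $f(w)=\theta$ for $w\ge RT$. If $f(1)\ge\theta/2$, let $w=1$. Otherwise some $w\in\{100,100^2,\dots\}$ satisfies $f(w)-f(w/100)\ge c\theta/\log T$, and we take that $w$.

Fix a maximizing slope for $f(w)$, and cut its strip at time $T$ into $1000$ equal intervals. Let $uT$ be the center of the interval most likely to contain a particle on the event defining $f(w)$. We claim that, after reflecting the first coordinate if necessary, each of the following events has probability at least $\theta'=c'\theta/\log T$.

- *Travel.* All particles up to time $T$ have $|x_1-ut|\le2w$, and some particle at time $T$ has $|x_1-uT|\le w/1000$.
- *Exit.* At some time $t\le T$ a particle has $x_1-ut>w/100$, and up to the first such time all particles have $|x_1-ut|\le(2R+1)w$.

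Travel has probability at least $f(w)/1000$. If $w>1$, then with probability at least $f(w)-f(w/100)$ the process stays in the maximizing strip and leaves $\{|x_1-ut|\le w/100\}$. One side accounts for at least half of this probability, which gives Exit. If $w=1$, then $|u|\le R+1$, and a birth at $e_1$ or $-e_1$ at time $1$ gives Exit. This proves the claim.

Set $v=u+w/(400T)$ and $W=2(2R+4)w$. A *left move* is a Travel. A *right move* is an Exit, followed by a Travel of the process started from the exiting particle alone. Each move succeeds with probability at least $\theta'^2$ and lasts between $T$ and $2T$. Its final particle is displaced in $y$ by at least $w/1000$ in the stated direction. All its particles stay within $W/2$ of the initial value of $y$.

Fix $j$ and concatenate moves, restarting each time from the final particle alone. Move left when that particle has $y>jW$, and right otherwise. Within $n_0=6000(2R+4)+1$ successful moves, the final particle comes within $W/2$ of $jW$. From then on there is always a particle within $W$ of $jW$. All these moves take place in $\{|y|\le4W\}$, so their particles belong to the restricted process.

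Take $N=2n_0+1$. By the strong Markov property, $N+1$ consecutive moves succeed with probability at least $\theta'^{2(N+1)}$, and they give the requirement for $j$. The seven requirements are monotone events, so Harris' inequality completes the proof. $\square$

## 4. Non-existence of quasi-stationary distributions

**Theorem 4.1.** *For every $d\ge3$ there are a neighborhood $\mathcal N$ and a non-empty open set of subcritical rules whose processes modulo translations have no QSD. For each of these rules there is $\lambda_1<1<\lambda_c$ such that, for all $\lambda\in(\lambda_1,\lambda_c)$, the rule $p_\lambda$ has no QSD and its survival probability lies between two negative powers of $t$ for large $t$.*

We deduce this from the following estimate.

**Theorem 4.2.** *For every $d\ge3$ and $a>0$ there are a neighborhood $\mathcal N$ and a non-empty open set $\mathcal O$ of rules such that each $p\in\mathcal O$ satisfies, for some $b<\infty$ and all large $t$,*
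$$t^{-b}\le\mathbb P(\tau>t)\le t^{-a}.$$

*Remark 4.3.* Since $a$ is arbitrary, no fixed number of finite moments of $\tau$, or of $\sum_t|\eta_t|$, implies an exponential tail. For additive models, a finite mean of $\sum_t|\eta_t|$ suffices.

*Proof of Theorem 4.1.* If $p\in\mathcal O$, then $p_\lambda\in\mathcal O$ for $\lambda$ near $1$. So $p$ is subcritical, and by monotonicity a polynomial lower bound holds for all $\lambda$ above some $\lambda_1<1$. Theorem 3.1 gives the upper bound for $\lambda<\lambda_c$. If $\nu$ were a QSD for such a $\lambda$, attractiveness would give $\mathbb P(\tau>t)\le\mathbb P^\nu(\tau>t)=\vartheta^t$ with $\vartheta<1$. This contradicts the lower bound. $\square$

The rest of the paper proves Theorem 4.2.

### 4.1. Definition of the rules

Let $\kappa$ be the reciprocal of a large integer, and let $M=\kappa^{-7}$. Put $u_+=e_2$ and $u_-=2e_2$. For $\sigma=\pm1$, there is a *$\sigma$-pair at $x$* if $x+u_\sigma$ and $x-u_\sigma$ are both occupied. There is one *near $x$* if there is one at $x+je_2$ for some $|j|\le2M$. The site $x$ is *$\sigma$-enabled* if at least one of the following holds:

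(i) there are $\sigma$-pairs near both $x+\sigma e_1$ and $x+3\sigma e_1$;

(ii) there are $(-\sigma)$-pairs near both $x+e_3$ and $x-e_3$.

Define $q(\eta-x)$ as follows.

- It equals $\kappa$ if, for some $\sigma$, the site $x$ is $\sigma$-enabled and one of $x\pm u_\sigma$ is occupied. We choose one such site as the *parent* of $x$.
- Otherwise it equals $\kappa^4$ if there is a pair at some $x'$ with $|x'_2-x_2|\le10M$ and $|x'_i-x_i|\le10$ for $i\ne2$.
- Otherwise it equals $0$.

The function $q$ is increasing, and it depends only on
$$\mathcal N=\{x:|x_2|\le11M,\ |x_i|\le10\text{ for }i\ne2\}.$$
Let $\mathcal O$ be the set of rules $p$ on $\mathcal N$ with $|p-q|<\kappa^8$ and $p(\eta)>0$ for all non-empty $\eta\subseteq\mathcal N$. It is open and contains $q+\frac12\kappa^8\mathbf 1_{\eta\ne\emptyset}$. Fix $p\in\mathcal O$.

The following picture motivates the definition. Pairs form two species living in the layers $x_3=\text{const}$. Under (i), patches of the two species drift in opposite directions along $e_1$ and shrink. Under (ii), each species produces the other, except in the top and bottom layers. A stack of $m$ layers therefore loses its outer layers one by one, while the inner ones lengthen geometrically. It lives for time $e^{cm}$ and is created with probability $e^{-Cm}$. Growth along $e_2$ repairs random deaths, as in the stable rules of [Too80, LR25].

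The *block* of $(x,t)$ is $(x_1,\lfloor x_2/M\rfloor,x_3,\dots,x_d,t)\in\mathbb Z^D$. The block of a pair at $x$ at time $t$ is that of $(x,t)$.

### 4.2. Upper bound

Give $(x,t)$ weight $8$ if $U_{x,t}$ is within $\kappa^8$ of $0$, $\kappa^4$ or $\kappa$. Otherwise give it weight $4$, $1$ or $0$, according as $U_{x,t}$ lies in $(0,\kappa^4)$, $(\kappa^4,\kappa)$ or $(\kappa,1]$.

At points of weight other than $8$, the rules $p$ and $q$ give the same outcome. An occupied point of this kind has weight $4$ or $1$. If it has weight $4$, we call it a *root*, and there is a pair at the previous time within block distance $10$. If it has weight $1$, it has a parent.

A block is *bad* if, for some $(x,t)$ in it, the set $\{x+je_2:|j|\le20\}\times[t-7,t]$ has total weight at least $8$. This has probability at most $CM\kappa^8=C\kappa$. Distinct blocks whose second coordinates agree modulo $2$ and whose times agree modulo $8$ use disjoint variables. So the set $E$ of bad blocks satisfies (2.4) with $\delta=(C\kappa)^{1/16}$.

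**Lemma 4.4.** *Suppose that $t\ge8$ and the block of $(x,t)$ is not bad.*

*(a) If $x\in\eta_t$, following parents from $(x,t)$ leads to a root in at most three steps.*

*(b) If $\eta_t$ has a $\sigma$-pair at $x$, then $x+u_\sigma$ is $\sigma$-enabled in $\eta_{t-1}$.*

*Proof.* Eight points of weight $1$, or four of them and a root, would make the block bad. This proves (a), and it applies also to both particles of a pair at $x$.

Their two lines of parents end at the same root, since two roots weigh $8$. If their parents were distinct, the lines would contain four points of weight $1$ and a root. So they have a common parent. Thus $2u_\sigma$ is a sum of two vectors from $\{\pm e_2,\pm2e_2\}$, and both must equal $u_\sigma$. This proves (b). $\square$

For large $t$, let $n$ be the largest integer with $\rho_n<t$. We claim that

$$\tau>t\quad\Longrightarrow\quad E_n\text{ has a point within distance }12t\text{ of the origin}.\tag{4.5}$$

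We have $t\le\rho_{n+1}\le L^{2\gamma^n}$. So (4.5) and Lemma 2.5 give
$$\mathbb P(\tau>t)\le(25t)^D\,t^{-\log(1/\delta)/(28\log L)},$$
which is at most $t^{-a}$ for large $t$ if $\kappa$ is small.

Suppose that (4.5) fails. Consider the windows of level below $n$, together with one window of level $n$, the ball of radius $\rho_n$ around the origin. Starting from a particle of $\eta_t$, we move backwards in time through particles and pairs.

1. From a particle or pair in a bad block, move to a particle at the previous time in the neighborhood of a current particle. One exists because $p(\emptyset)=0$.
2. From a particle in any other block, follow parents to a root and then move to a pair. This takes at most four steps.
3. From a $\sigma$-pair in any other block, use Lemma 4.4(b). If (i) holds, move to one of its two $\sigma$-pairs; this is a *regular step*. Otherwise move to one of the two pairs in (ii); this is a *switch*.

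We stop as soon as one of these operations ends at a time below $8$. The blocks visited form a path. It stays within distance $12t$ of the origin, so it avoids $E_n$, and it ends within distance $100$.

It remains to specify the choices in operation 3. At every switch we increase $x_3$ if the initial particle has $x_3\ge0$, and decrease it otherwise. The two options in a regular step change $\ell_\sigma(z)=\sigma z_1+2z_D$ by $-1$ and $+1$. If the current block lies in a window, let $c$ be the center of the lowest-level such window, and take the option that increases $|\ell_\sigma(\cdot-c)|$. Otherwise take either.

Let $B$ be the number of bad blocks on the path, and let $S$ be the set of times at which a non-regular step starts. Operations 1 and 2 account for at most $5B+4$ steps, each changing $x_3$ by at most $10$. Regular steps leave $x_3$ unchanged. So there are at most $100+10(5B+4)$ switches, and

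$$|S|\le200(B+1).\tag{4.6}$$

We now show that each bad block costs many non-regular steps. By Lemma 2.6(b) and our choices, every crossing of a window contains a non-regular step. For $k<n$, let $h_k$ count the $k$-islands visited by the path whose windows do not contain its starting point. Each of them supplies $m_k$ elements of $S$, more than $L_k$ apart.

Let $s_k$ be the largest size of a subset of $S$ with gaps greater than $L_k$. Then
$$s_k\ge s_{k+1}+(m_k-2)h_k.$$
To see this, take a set attaining $s_{k+1}$. The times supplied by one island span at most $2\rho_k$. Hence at most one element of that set is within $L_k$ of any of them, and it is within $L_k$ of at most two. We can add all the others, because times supplied by different $k$-islands differ by at least $L_{k+1}/96>L_k$.

Summing over $k$, and using $m_k-2\ge400w_k$, we obtain $|S|\ge400\sum_{k<n}w_kh_k$.

Each bad block on the path was deleted from some $k$-island with $k<n$. An island loses at most $w_k$ points, and at most one window of each level contains the starting point. Therefore
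$$B\le\sum_{k<n}w_k(h_k+1)\le|S|/400+4\gamma^n.$$
With (4.6), this gives $|S|\le2000\gamma^n$. But the path also makes $m_n$ crossings of the window around the origin, so $|S|\ge m_n\ge3000\gamma^n$. This contradiction proves (4.5).

### 4.3. Lower bound

Choose $0<r<\kappa^8$ smaller than every positive value of $p$. Let $U'$ be an i.i.d. uniform field, and independently declare each space-time point *forced* with probability $r$. Set $U=rU'$ at forced points and $U=r+(1-r)U'$ elsewhere. Then $U$ is an i.i.d. uniform field, and $U\le U'+r$. A forced point is occupied whenever its neighborhood was non-empty at the previous time.

We now call a block *good* if, for each $\sigma$, it contains points $(x,t)$ and $(x\pm u_\sigma,t)$ with
$$U'_{x,t-1}<\kappa^4/2,\qquad U'_{x+u_\sigma,t}<\kappa/2,\qquad U'_{x-u_\sigma,t}<\kappa/2.$$
A block fails to be good with probability at most $2(1-\kappa^6/8)^{\lfloor M/5\rfloor}$. Blocks whose times have the same parity are independent. So the set $E$ of blocks that are not good satisfies (2.4), with $\delta\to0$ as $\kappa\to0$. Islands and windows now refer to this set. By Lemma 2.5, a.s. every point of $E$ belongs to an island of some level.

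A *state* is a pair $(z,\sigma)$, where $z$ is a block. It is *realized* if $z$ is the block of a $\sigma$-pair of the process, and some pair at the previous time has its block within distance $3$ of $z$. For $j=\pm1$ and $z'=z+je_2-e_D$, consider two moves, each with two successors:

- a *regular move* has successors $(z'+\sigma e_1,\sigma)$ and $(z'+3\sigma e_1,\sigma)$;
- a *switch* has successors $(z'+e_3,-\sigma)$ and $(z'-e_3,-\sigma)$.

**Lemma 4.7.** *If $z$ is good and both successors of some move are realized, then $(z,\sigma)$ is realized.*

*Proof.* Take $(x,t)$ as in the definition of a good block. There is a pair at time $t-2$ within block distance $6$, so $x\in\eta_{t-1}$. The successors make both sites $x\pm u_\sigma$ $\sigma$-enabled at time $t-1$. Hence both are occupied at time $t$. A successor also provides the required pair at time $t-1$. $\square$

Let $T$ be large and $m=\lceil3\log T\rceil$. Starting from the state $(Te_D,+)$, we choose a move at each state and follow both successors. This gives a tree of paths. At a state $(z,\sigma)$ with time $t$, the choice is as follows.

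- If $t>2m$, put $s=t-2m+10$. Make a regular move if $\sigma z_1\le s-5$, and switch otherwise.
- If $t\le2m$, stop if $|z_3|\ge t-m$, and switch otherwise.
- If $z$ lies in a window, choose $j$ to increase $|z_2-c_2|$, where $c$ is the center of the lowest-level such window. Otherwise choose $j$ to move $z_2$ towards $0$, with $j=1$ when $z_2=0$.

The tree depends only on $U'$. Suppose that $Te_D$ lies in no window. A path reaching $E$ would then contain a crossing of a window, which is impossible by Lemma 2.6(b) with $\ell(z)=z_2$. So all blocks of the tree are good. By Lemma 4.7, we have $\tau>T$ provided that all leaves are realized. We next locate the leaves.

*First and third coordinates.* While $t>2m$, the first move is regular, and a regular move from $|z_1|\le s$ ends with $-s\le\sigma z_1\le s-1$, for the updated $s$. A switch therefore starts with $s-4\le\sigma z_1\le s-1$. It preserves $|z_1|\le s$, and the next move in this time range is regular.

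After a switch made at value $s$, the difference between the current values of $s$ and $\sigma z_1$ is at least $2s-5$. Each regular move lowers this difference by at most $4$, and the next switch requires it to be at most $4$. So the next switch occurs at a value at most $s/2+5/4\le2s/3$.

It follows that there are at most $1+\log T/\log\frac32<m$ switches before time $2m$ is reached. At that time $|z_1|\le10$ and $|z_3|<m$. Each leaf thus has
$$m\le t\le2m,\qquad|z_1|\le10,\qquad|z_3|-(t-m)\in\{0,1\}.$$
Define the set of blocks
$$Y=\{\pm(t-m)^+e_3+te_D:1\le t\le2m\},$$
and let $Y'$ be its part with $t\ge m$. To each leaf $z$ we associate a nearest $y\in Y'$ with the same time.

*Second coordinate.* Let $R(y)$ be the smallest integer that is at least $L$ and at least every $L_{i+1}$ with $\operatorname{dist}(y,E_i)\le14L_{i+1}$. We claim that $|z-y|\le R(y)$.

Let $n$ be the number of steps on the path to $z$ since the second coordinate was last $0$. Then $|z_2|\le n$, so we may assume that $L_k\le n<L_{k+1}$ for some $k$. This final piece lies within distance $13n$ of $y$. After its first step, each step starting outside the windows lowers the absolute value of the second coordinate. So at least $(n-1)/2$ of its steps start in windows.

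By Lemma 2.6(a), the piece meets a window of some level $i\ge k$. Its center is within $\rho_i+13n\le14L_{i+1}$ of $y$. Hence $n\le R(y)$, which proves the claim.

*Realizing the leaves.* For small $\kappa$, Lemma 2.5 gives
$$\mathbb ER(y)^D\le(2L)^D+\sum_i(2L_{i+1})^D(29L_{i+1})^D\delta^{\gamma^i/14}\le C.$$
It also shows that $Te_D$ lies in a window with probability at most $\sum_i(3\rho_i)^D\delta^{\gamma^i/14}\le\frac14$. So, with probability at least $\frac12$, the point $Te_D$ lies in no window and $\sum_{y\in Y'}R(y)^D\le C'm$. Fix such a $U'$. For large $T$ it satisfies $2R(y)<m$ for all $y\in Y'$.

Let $F$ consist of $Y$ and the balls of radius $2R(y)$ around all $y\in Y'$. It has at most $C''m$ blocks, all at positive times. With conditional probability at least $r^{C''Mm}$, every point of these blocks is forced.

On that event, a block of $F$ is fully occupied whenever some block at the previous time, within distance $10$, contains a particle. In particular, all blocks of $Y$ are fully occupied. Let $y\in Y'$ have time $t$. Its ball contains a block of $Y$ at time $t-2R(y)$. From there, steps of length at most $10$ inside the ball reach every block within $R(y)$ of $y$ at times $t-1$ and $t$. These blocks are fully occupied, so every leaf is realized.

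We conclude that
$$\mathbb P(\tau>T)\ge\tfrac12\,r^{C''M\lceil3\log T\rceil}\ge T^{-b}$$
for some $b<\infty$. This completes the proof of Theorem 4.2. $\square$
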